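\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\E}{\mathbf{E}}
\newcommand{\PE}{\widetilde{\mathbf{E}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Po}{\mathrm{Po}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}

\title{On certifying the non-3-colourability of random graphs.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract.} We show that for $d\leq 14$, any sum-of-squares proof that a random $d$-regular graph on $n$ vertices has no 3-colouring almost surely has degree $\Omega(n)$. This is sharp, since degree $2$ suffices from $d=15$ on. The same lower bound holds for a random graph with $cn$ edges when $c<3.399$, far above the density at which 3-colourings disappear. For $k$ colours, we locate the transition from linear degree to degree $2$ at $c=(2+o(1))k^2$.

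\section{Introduction}

Since Erd\H{o}s and R\'enyi \cite{ER}, much effort has gone into deciding when the uniform random graph $G(n,m)$ with $m\sim cn$ edges can be coloured with $k$ colours. For $k=3$ it almost surely can if $c\leq 2.015$ \cite{AM}. Dubois and Mandler \cite{DM} showed that it almost surely cannot if $c\geq 2.4682$, and Ayre, Coja-Oghlan and Greenhill \cite{ACG} lowered this to $2.3485$, close to the predicted threshold of about $2.3435$. (The corresponding threshold for random $k$-SAT has recently been determined \cite{AV}.) Likewise, a first-moment computation shows that a random $d$-regular graph $G_{n,d}$ is almost surely not 3-colourable for $d\geq6$.

These upper bounds are obtained by averaging over all graphs. They give no way of verifying that the particular graph one has drawn is not colourable. There is thus a second threshold problem: at what density does non-colourability acquire a short proof?

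The strongest general method available is that of sums of squares. Write $k$-colourability as the system of equations
\[
X_{v,i}^2-X_{v,i}=0,\qquad \sum_{i=1}^kX_{v,i}-1=0,\qquad X_{u,i}X_{v,i}=0\quad(uv\mbox{ an edge}).
\]
A \emph{refutation of degree $2s$} is an identity
\begin{equation}\label{sos}
-1=\sum_a f_a^2+\sum_b g_bp_b ,
\end{equation}
where the $p_b$ are the left-hand sides above, the $f_a$ and $g_b$ are real polynomials, and every term has degree at most $2s$. Hoffman's eigenvalue bound \cite{Hof} is a refutation of degree $2$. It succeeds on random graphs once the average degree exceeds roughly $4k^2$, and degree $2$ fails below that point; see Banks, Kleinberg and Moore \cite{BKM} and Banks and Trevisan \cite{BT}. Colourings, however, already disappear at average degree about $2k\log k$. Bandeira, Banks, Kunisky, Moore and Wein \cite{BBKMW} have given evidence for the conjecture that no efficient method does essentially better than Hoffman's.

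Proven lower bounds have mostly concerned weaker proof systems: resolution \cite{BCMM} and, more recently, polynomial calculus \cite{CRNPR}. For sums of squares there are bounds of constant degree for independent sets in sparse random graphs \cite{KPX}, and of logarithmic degree for colouring dense random graphs \cite{PX}. Linear bounds are known for random constraints that support a pairwise independent distribution \cite{BCK,KMOW}, which the constraint `two colours differ' does not. For 3-colouring random graphs we know of no earlier bound beyond degree $2$.

This paper proves linear lower bounds, and shows that they persist essentially up to the point where Hoffman's bound takes over. Put
\begin{equation}\label{gamma}
\gamma_k=\frac12\min_{\lambda>0}\frac{\lambda}{\Pr\left(\Po(\lambda)\geq (k-1)^2\right)} .
\end{equation}
Then $\gamma_k\geq (k-1)^2/2$ by Markov's inequality, and $\gamma_3=3.399\ldots$. Say that a random graph is \emph{hard} for $k$ colours if, for some constant $\delta>0$, it almost surely has no refutation of degree at most $\delta n$. Say that it is \emph{easy} if it almost surely has a refutation of degree $2$.

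\begin{thm}\label{main}
Let $k\geq3$, $d\geq 3$ and $c>0$ be fixed, and let $m\sim cn$.
\begin{enumerate}
\item[(a)] $G_{n,d}$ is hard if $d\leq(k-1)(4k-5)$, and easy if $d\geq4(k-1)^2-1$. For three colours, it is therefore hard when $d\leq14$ and easy when $d\geq15$.
\item[(b)] $G(n,m)$ is hard if $c<\gamma_k$.
\item[(c)] For every $\varepsilon>0$ and $k\geq k_0(\varepsilon)$, $G(n,m)$ is hard if $c\leq(2-\varepsilon)k^2$, and easy if $c\geq(2+\varepsilon)k^2$.
\end{enumerate}
\end{thm}

The easy halves are known, and the hard halves are our contribution. By the size--degree relation of \cite{AH}, every refutation of a hard graph contains $2^{\Omega(n)}$ monomials. In particular this applies to the graphs at the density $2.4682$ of \cite{DM}. We do not improve the bounds on the colourability threshold itself, and for $G(n,m)$ we locate the second threshold only asymptotically in $k$.

Section 2 shows that refutations of linear degree are ruled out by a locally defined random colouring whose correlations vanish \emph{exactly} along all long paths. Defining local distributions on closures is an idea of \cite{BGMT,BCK,KMOW}, and long paths are removed as in \cite{CMM}. Our positivity proof is different from theirs: it is a continuity argument, of the kind used with the Ihara--Bass formula in \cite{FM,BT}. Section 3 gives a very simple colouring of the required type, which is enough for (b). For the sharp results we start from the equitable colourings planted in \cite{BBKMW}. Section 4 makes their correlations decay at an arbitrarily fast exponential rate, and Section 5 cancels what remains. Section 6 applies all this to random graphs.

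\section{Decoupled systems on sparse graphs.}

In all that follows $k\geq3$ is fixed, $[k]=\{1,\ldots,k\}$, and `almost surely' (a.s.) means with probability tending to $1$. A function on a product of finite sets has \emph{degree at most $s$} if it is a sum of functions each depending on at most $s$ coordinates.

A \emph{pseudo-colouring of level $s$} of $G=(V,E)$ is a linear functional $\PE$ on the functions of $x\in[k]^V$ of degree at most $2s$, such that:
\begin{itemize}
\item $\PE 1=1$, and $\PE f^2\geq0$ for every $f$ of degree at most $s$;
\item for each edge $uv$, $\PE g=0$ if $g$ depends on at most $2s$ coordinates and vanishes whenever $x_u\neq x_v$.
\end{itemize}
Substituting $X_{v,i}=\one\{x_v=i\}$ in (\ref{sos}) and applying $\PE$ would give $-1\geq0$. So a pseudo-colouring of level $s$ excludes refutations of degree $2s$.

A \emph{system} on $G$ has a variable $x_v\in[k]$ for each vertex and a variable $x_e$, with finitely many values, for each edge. Under the \emph{reference measure}, whose expectation we write $\E$, all variables are independent, $x_v$ is uniform, and $x_e$ has a given law of full support. A vertex $v$ \emph{sees} $x_v$ and the $x_e$ with $e\ni v$. The system specifies, for each $v$, a joint law of the variables seen by $v$, under which each single variable has its reference law. Let $w_v$ be its density with respect to the reference measure, and put
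\[
\langle f\rangle_A=\E\Big[f\prod_{v\in A}w_v\Big]\qquad(A\subseteq V).
\]
The system is \emph{proper} if $w_uw_v=0$ whenever $uv$ is an edge and $x_u=x_v$. The \emph{weight} of a colouring $\tau$ of $A$ is $\langle\one\{x_v=\tau_v\mbox{ for all }v\in A\}\rangle_A$.

An \emph{$\ell$-path} is a path $v_0v_1\ldots v_{\ell+1}$. Its \emph{inner vertices} are $v_1,\ldots,v_\ell$, its \emph{end edges} are $e=v_0v_1$ and $e'=v_\ell v_{\ell+1}$, and its other edges are \emph{inner}. The system is \emph{$L$-decoupled} if every $L$-path satisfies
\begin{equation}\label{dec}
\E\left[w_{v_1}\cdots w_{v_L}\mid x_e,x_{e'}\right]=1 .
\end{equation}
Along a chordless path, the two-edge marginals of the vertex laws define a Markov chain of edge variables, and (\ref{dec}) says that its two ends are independent.

Finally, let $e(A)$ be the number of edges of the induced subgraph $G[A]$, and let $\beta(A)$ be its cycle rank, that is, $e(A)-|A|$ plus the number of components. We call $G$ \emph{$(N,L)$-sparse} if it has girth at least $32L$ and
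\[
\beta(A)\leq\eta|A|\quad\mbox{whenever }|A|\leq N,\qquad\mbox{where }\eta=\frac1{32L}.
\]
This property passes to subgraphs.

\begin{prop}\label{psd}
An $(N,L)$-sparse graph carrying a proper $L$-decoupled system has a pseudo-colouring of level $s=\lfloor N/(1200L^2)\rfloor$.
\end{prop}

In the next two lemmas, $G$ is $(N,L)$-sparse and the system is $L$-decoupled, but it need not be proper. Let $M\subseteq A$. A \emph{removable piece} of $A$ is either a vertex outside $M$ of degree at most $1$ in $G[A]$, or a run of $L$ consecutive vertices outside $M$, each of degree $2$ in $G[A]$. If there is no removable piece, $A$ is \emph{$M$-reduced}.

\begin{lem}\label{closure}
(i) If $A$ is $M$-reduced and $|A|\leq N$, then $|A|\leq4L|M|$.

(ii) If $|M|\leq N/(8L)$, then one of the $M$-reduced sets of size at most $N$ contains all the others. This set $\overline M$ increases with $M$. If $f$ depends only on variables seen by $M$, then $\langle f\rangle_A=\langle f\rangle_{\overline M}$ for all $A\supseteq\overline M$ with $|A|\leq N$.
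\end{lem}

\begin{proof}
(i) Write $\beta=\beta(A)$, and let $W$ consist of $M$ and the vertices of degree at least $3$ in $G[A]$. Every component meets $W$, for otherwise it would be a long cycle containing a removable piece. Suppressing the vertices outside $W$ leaves a multigraph with at most $|W|+\beta$ edges, each of which has absorbed fewer than $L$ vertices. Counting degrees gives $3(|W|-|M|)\leq2(|W|+\beta)$. Hence
\[
|A|\leq L(|W|+\beta)\leq3L(|M|+\beta)\leq3L|M|+\tfrac3{32}|A|,
\]
and (i) follows.

(ii) Suppose $A'\subseteq A$ and $A'$ is $M$-reduced. Then no removable piece of $A$ meets $A'$. Indeed, a vertex of $A'\setminus M$ already has two neighbours in $A'$, so a run meeting $A'$ would lie in $A'$ and be removable there. It follows that a union of two $M$-reduced sets is $M$-reduced. If both have size at most $N$ then so does the union, by (i). Since $M$ is itself $M$-reduced, $\overline M$ exists. If $M\subseteq M'$ then $\overline M\cup M'$ is $M'$-reduced, which gives monotonicity.

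Deleting a removable piece does not change $\langle f\rangle_A$. To see this, integrate over all the variables seen by the piece, except the at most two edges joining it to the rest of $A$. These variables occur neither in $f$ nor in the other factors. The factors of the piece integrate to $1$, by the condition on marginals or by (\ref{dec}). Repeated deletion leads from $A$ to an $M$-reduced set containing $\overline M$, which must be $\overline M$.
\end{proof}

For each variable choose an orthonormal basis of functions that includes the constant $1$. A \emph{monomial} is a product of basis functions, one for each variable. Its \emph{support} is the set of variables whose factor is not $1$. If the support of $\chi$ is seen by a set $M$ with $|M|\leq N/(16L)$, put $\PE\chi=\langle\chi\rangle_{\overline M}$. Comparing two choices of $M$ with their union shows that this is well defined. Extending by linearity, we get
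\begin{equation}\label{local}
\PE f=\langle f\rangle_{\overline M}\quad\mbox{if $|M|\leq N/(16L)$ and $f$ depends only on variables seen by $M$.}
\end{equation}
In particular $\PE1=1$, since $\overline\emptyset=\emptyset$. In the next lemma, degrees refer to vertex and edge variables together.

\begin{lem}\label{nondeg}
Suppose that all the $w_v$ are strictly positive. For every $f\neq0$ of degree at most $s$, there is a $g$ of degree at most $s$ with $\PE[fg]>0$.
\end{lem}

\begin{proof}
Among the monomials occurring in $f$, let $\chi_0$ have a support $S$ of maximum size. Put $\rho(A)=(1+2\eta)|A|-e(A)$. By sparsity, $\rho(A)\geq\eta|A|$ when $|A|\leq N$. At most $2s$ vertices see a variable of $S$. Let $H$ minimize $\rho$ among the sets of size at most $N$ that contain all of them. Then $\eta|H|\leq(1+2\eta)2s$, so $|H|+s\leq69Ls\leq N/(16L)$. We shall project $f$ onto the variables seen by $H$.

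Let $\chi$ be a monomial of $f$ with support $T$, and let $T'$ be the part of $T$ not seen by $H$. Choose a set $M$ of at most $|T'|$ vertices outside $H$ that sees $T'$, and put $O=\overline{H\cup M}\setminus H$. We claim that
\begin{equation}\label{attach}
\mbox{at most $|T'|$ edges join $O$ to $H$, and $O=\emptyset$ if $T'=\emptyset$.}
\end{equation}
Consider a component $O'$ of $G[O]$ that contains $j$ vertices of $M$ and sends $a$ edges to $H$. It is reduced with respect to those $j$ vertices together with the ends of those $a$ edges. Hence $|O'|\leq4L(j+a)$. By the choice of $H$,
\[
0\leq\rho(H\cup O')-\rho(H)\leq1-a+2\eta|O'|\leq1-a+\frac{j+a}4 .
\]
Thus $a\leq(4+j)/3$, which for $j\geq1$ gives $a\leq j$. If $j=0$, then $a\leq1$ and $|O'|\leq4L$, so $G[O']$ is a tree. One of its vertices then has degree at most $1$ in $G[H\cup O]$ and is removable, which is impossible. Summing over components proves (\ref{attach}).

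Let $P\chi$ be the conditional expectation of $\chi\prod_{v\in O}w_v$, under the reference measure, given the variables seen by $H$. By (\ref{local}), every function $g$ of these variables satisfies
\[
\PE[\chi g]=\langle\chi g\rangle_{H\cup O}=\langle g\,P\chi\rangle_H .
\]
The function $P\chi$ depends only on $T\setminus T'$ and on the edges between $O$ and $H$. By (\ref{attach}) it has degree at most $|T|$. If $T'=\emptyset$ then $P\chi=\chi$; this covers $\chi_0$. If $T'\neq\emptyset$ then $\chi_0$ does not occur in $P\chi$, because $|T\setminus T'|<|S|$ and no edge leaving $H$ belongs to $S$.

Extend $P$ linearly and take $g=Pf$. The coefficient of $\chi_0$ is the same in $g$ as in $f$, so $g\neq0$. Therefore $\PE[fg]=\langle g^2\rangle_H>0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{psd}]
For $0\leq t\leq1$ replace every $w_v$ by $1-t+tw_v$. On functions of mean zero, this multiplies each transition operator along a path by $t$. So the new system is still $L$-decoupled. Let $\PE_t$ be its functional, and consider the symmetric form $(f,g)\mapsto\PE_t[fg]$ on the finite-dimensional space of functions of degree at most $s$.

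This form is continuous in $t$. It is positive definite at $t=0$, where $\PE_0=\E$. By Lemma \ref{nondeg} it is nondegenerate for every $t<1$. Hence it is positive definite for $t<1$, and positive semidefinite at $t=1$. Now restrict $\PE_1$ to functions of the vertex variables. The condition on edges follows from (\ref{local}) and properness.
\end{proof}

Random graphs have a few edges that must be set aside. They can be restored by conditioning.

\begin{cor}\label{restore}
Let $F$ be a set of at most $s/4$ edges of $G$, such that $G-F$ satisfies the hypotheses of Proposition \ref{psd}. Suppose that whenever $|A|\leq N$, some proper colouring of $G[A]$ has positive weight in the system on $G-F$. Then $G$ has a pseudo-colouring of level $\lfloor s/2\rfloor$.
\end{cor}

\begin{proof}
Let $I$ be the indicator that no edge of $F$ is monochromatic. It depends on at most $s/2$ vertices, and $\PE I>0$ by (\ref{local}). Since $f^2I=(fI)^2$, the functional $f\mapsto\PE[fI]/\PE I$ has the required properties.
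\end{proof}

\section{A greedy system.}

Put $q=(k-1)^2$. Greedy colouring can fail at a vertex with $k$ coloured neighbours. Yet as many as $q$ colours can be \emph{pairwise} independent and still always leave one colour free.

\begin{lem}\label{greedy}
Let $\ell\geq1$, and let $G$ have girth greater than $2\ell+2$. Suppose $G$ has an orientation with in-degrees at most $q$ and no directed path of more than $\ell$ edges. Then $G$ carries a proper $2\ell$-decoupled system. In this system, a proper colouring of $G[A]$ has positive weight provided that no vertex of $A$ has $k$ in-neighbours in $A$ of the same colour.
\end{lem}

\begin{proof}
Let each $x_e$ be uniform on $[k]$. At a vertex $v$, draw $x_v$ uniformly and copy it to all outgoing edges. Then take a uniformly random sequence of length $q$ in which each colour other than $x_v$ occurs $k-1$ times, and assign distinct terms of it to the incoming edges. This system is proper, and the statement on weights is clear.

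Two terms of the sequence are equal with probability $(k-2)/(q-1)=1/k$. By symmetry between the colours, they are independent. A $2\ell$-path has $2\ell+1$ edges, so it is not a union of two directed paths. Hence one of its inner vertices is the head of both its path edges. At this vertex the Markov chain along the path forgets its past.
\end{proof}

The next lemma supplies the colourings needed in Corollary \ref{restore}.

\begin{lem}\label{small}
Suppose every set of $a\geq1$ vertices of a graph spans fewer than $9a/8$ edges. Let some of the edges be oriented, with in-degrees at most $q$. Then there is a proper $k$-colouring in which no vertex has $k$ in-neighbours of the same colour.
\end{lem}

\begin{proof}
There is a vertex $v$ which either has degree at most $1$, or has degree $2$ and two neighbours of degree $2$. Otherwise the graph would arise from a multigraph of minimum degree at least $3$ by subdividing each edge at most twice, and its ratio of edges to vertices would be at least $9/8$.

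Colour the graph without $v$ by induction. If $v$ has a single neighbour $u$ and is an in-neighbour of $u$, then $u$ has at most $q-1$ other in-neighbours. Some colour other than that of $u$ occurs fewer than $k-1$ times among them, and we give it to $v$. In all other cases, any colour absent from the neighbours of $v$ will do.
\end{proof}

\section{Speeding up the decay of correlations.}

In this section and the next, $\Delta=(k-1)(4k-5)$. A \emph{model} consists of:
\begin{itemize}
\item a finite set $Y$ of \emph{ports}, with a law $\pi$ of full support and a colour map $\sigma:Y\to[k]$ that is uniform under $\pi$;
\item an exchangeable law $\psi$ on $Y^\Delta$ with marginals $\pi$, under which all coordinates have the same colour;
\item a symmetric coupling of $\pi$ with itself, whose density $\kappa(y,y')$ with respect to $\pi\otimes\pi$ vanishes when $\sigma(y)=\sigma(y')$.
\end{itemize}
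A vertex draws one port for each of its half-edges from $\psi$, and $\kappa$ couples the two ports of an edge. Let $B$ and $K$ be the self-adjoint Markov operators on $L^2(\pi)$ given by two coordinates of $\psi$ and by $\kappa$, respectively. Let $\Pi$ be the projection onto constants. The \emph{rate} of the model is the spectral radius of $KB$ on functions of mean zero. The model is \emph{soft} if $\kappa(y,y')>0$ whenever $\sigma(y)\neq\sigma(y')$. The simplest soft coupling is
\[
\kappa_*(y,y')=\frac k{k-1}\one\{\sigma(y)\neq\sigma(y')\},
\]
and we write $K_*$ for its operator.

\begin{prop}\label{fast}
For every $\mu>0$ there is a soft model of rate less than $\mu$.
\end{prop}

We shall couple a base model weakly to an auxiliary random field, and tune the covariance of this field by Runge's theorem. The relevant compact subset of the complex plane is
\[
\Gamma=\{z:|z|\leq\sqrt{\Delta-1}\}\cup[-(\Delta-1),\Delta-1].
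\]
The value of $\Delta$ matters only in the following lemma.

\begin{lem}\label{base}
There is a model with operators $B$ and $K=J$, of rate less than $(\Delta-1)^{-1/2}$, such that $B$ is invertible and $B^{-1}-zJ$ is invertible on functions of mean zero for every $z\in\Gamma$.
\end{lem}

\begin{proof}
The ports are the pairs $(a,b)$ of distinct colours, with $\pi$ uniform and $\sigma(a,b)=a$. The edge coupling $J$ exchanges $a$ and $b$. Let $0<\theta<1/(\Delta-1)$. Under $\psi$ the common colour $a$ is uniform. With probability $(\Delta-1)\theta$, the second coordinates are a random arrangement in which every other colour occurs $\Delta/(k-1)$ times. Otherwise they are independent and uniform on the other colours. Thus $B$ is the identity on functions of $a$, and equals $-\theta$ on their orthogonal complement.

For $f$ of mean zero on $[k]$, the operator $BJ$ acts by
\[
f(b)\mapsto f(a),\qquad f(a)\mapsto-\frac{1+\theta}{k-1}f(a)-\theta f(b).
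\]
On the span of these functions, its eigenvalues are the roots of $x^2+\frac{1+\theta}{k-1}x+\theta$. At $\theta=1/(\Delta-1)$ the discriminant is negative exactly when $\Delta^2<4(k-1)^2(\Delta-1)$, which reduces to $4k>9$. So for $\theta$ slightly below $1/(\Delta-1)$, the roots are non-real and have modulus $\sqrt\theta$. On the functions of mean zero orthogonal to this span, $BJ=-\theta J$, whose eigenvalues are $\pm\theta$. None of these eigenvalues has its reciprocal in $\Gamma$.
\end{proof}

The next lemma lets us perturb a coupling without enlarging its support.

\begin{lem}\label{flow}
Consider a connected bipartite graph between finite probability spaces $(Y,\pi)$ and $(Y',\pi')$ of full support. For each $\varphi$ of mean zero on $Y$ there is a kernel $D$, supported on the edges of this graph, with $\int D(y,y')\,d\pi'(y')=\varphi(y)$ and $\int D(y,y')\,d\pi(y)=0$.
\end{lem}

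\begin{proof}
By linearity we may assume that $\varphi\pi$ is the difference of two unit masses. Join the two points by a path, and let $D\cdot(\pi\otimes\pi')$ give its edges the masses $+1$ and $-1$ alternately.
\end{proof}

We now construct the auxiliary field.

\begin{lem}\label{field}
For each neighbourhood $U'$ of $\Gamma$ there is $\gamma>0$ with the following property. Let $c(z)=\sum_{r\geq1}c_rz^r$ be a real polynomial with $|c|\leq\gamma$ on $U'$. Then there is a field $(u_v)$ on the $\Delta$-regular tree with covariance $c_r$ at each distance $r\geq1$. Each $u_v$ is the sign of a finite linear combination of independent standard Gaussians attached to the half-edges, and the rule defining the field commutes with the automorphisms of the tree.
\end{lem}

\begin{proof}
All implied constants depend only on $U'$ and $\Delta$. By Cauchy's estimate, $|c_r|\leq\gamma R_0^{-r}$ for some $R_0>\sqrt{\Delta-1}$. Put $g_r=\sin(\pi c_r/2)$ and $g(z)=\sum g_rz^r$. Then $g_r-\pi c_r/2=O(\gamma R_0^{-3r})$, and $R_0^3>\Delta-1$. Hence $g=O(\gamma)$ on a fixed neighbourhood of $\Gamma$.

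Let $\mathsf A$ be the adjacency matrix of the tree. The matrix of pairs at distance $r\geq1$ is $p_r(\mathsf A)$, where
\[
p_r(y+y')=\frac{(y^2-1)y^{r-1}-(y'^2-1)y'^{\,r-1}}{y-y'}\qquad\mbox{when }yy'=\Delta-1 .
\]
This follows from $p_1=x$, $p_2=x^2-\Delta$ and $p_{r+1}=xp_r-(\Delta-1)p_{r-1}$ for $r\geq2$. If $x=y+y'$ lies in $[-\Delta,\Delta]$, the segment from $y$ to $y'$ lies in $\Gamma$. Now $\sum g_rp_r(x)$ is the divided difference of $(z^2-1)g(z)/z$ at $y$ and $y'$, so it is $O(\gamma)$.

For small $\gamma$, the polynomial $S=1+\sum g_rp_r$ is therefore positive on $[-\Delta,\Delta]$. By the Markov--Luk\'acs theorem \cite[Theorem 1.21.1]{Sze}, it is a finite sum of terms $(\Delta\pm x)P(x)^2$, with $P$ a real polynomial.

For each term take fresh Gaussians $\zeta_{v,e}$, and put $W_v=\sum_{e=vw}(\zeta_{v,e}\pm\zeta_{w,e})/\sqrt2$. The field $W$ has covariance $\Delta\pm\mathsf A$. The sum of the fields $P(\mathsf A)W$ thus has covariance $S(\mathsf A)$, that is, variance $1$ and covariance $g_r$ at distance $r$. Its signs have covariance $\frac2\pi\arcsin g_r=c_r$.
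\end{proof}

\begin{proof}[Proof of Proposition \ref{fast}]
Let $Y,\pi,B,J$ be as in Lemma \ref{base}, and let $\cH$ be the space of functions of mean zero on $Y$. Fix an orthonormal basis of $\cH$, so that operators on $\cH$ are matrices.

\emph{Constants.} Choose finitely many $\varphi_\alpha\in\cH$ such that the matrices $\varphi_\alpha\varphi_\alpha^{T}$ form a basis of the real symmetric matrices. The bipartite graph $\sigma(y)\neq\sigma(y')$ is connected, since $k\geq3$. So Lemma \ref{flow} gives kernels $D_\alpha$ supported on it which, as operators, satisfy $D_\alpha1=\varphi_\alpha$ and $D_\alpha^*1=0$. Fix $\varepsilon>0$ with $2\varepsilon\sum_\alpha\max|D_\alpha|<1$.

For some $\mu_0<(\Delta-1)^{-1/2}$ we have $B(JB)^r=\Pi+O(\mu_0^r)$. Therefore, on $\cH$,
\begin{equation}\label{Zr}
Z_{\alpha,r}:=D_\alpha B(JB)^rD_\alpha^*=\varphi_\alpha\varphi_\alpha^T+O(\mu_0^r).
\end{equation}
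Fix $r_0\geq1$ such that, for each $r\geq r_0$, the $Z_{\alpha,r}$ form a basis of the symmetric matrices.

Let $U$ be the set of points at distance less than some small constant from $\Gamma$, so that $B^{-1}-zJ$ is invertible on $\cH$ throughout the closure of $U$. The set $U$ is star-shaped. Fix $\delta>0$ so small that $\Gamma\subset(1-\delta)U$ and that the symmetric matrix polynomial
\[
\Phi_0(z)=B^{-1}-z\big((1-\delta)J+\delta K_*\big)-(\delta\varepsilon z)^2\sum_\alpha Z_{\alpha,0}
\]
is invertible throughout $U$.

\emph{The enlarged model.} Put i.i.d.\ labels from a finite set on the half-edges of the $\Delta$-regular tree. Suppose we are given mutually independent fields $u^\alpha$ on the vertices, with mean zero and values in $[-1,1]$. Suppose that $u^\alpha_v$ is computed from the labels within bounded distance of $v$, by a rule commuting with automorphisms. Let $c_{\alpha,r}$ be the covariance of $u^\alpha$ at distance $r\geq0$.

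Cutting an edge $e=vw$ in the middle leaves two labelled rooted trees. Truncate them at a large fixed depth, and let $\omega_{v,e}$ be the ordered pair of their isomorphism classes, that of $v$ coming first. This pair determines $u_v^\alpha$, which we write $u^\alpha(\omega)$. Let $\nu$ be its law. Let $J_1$ exchange the two classes, and let $B_1$ be the Markov operator given by two half-edges at one vertex.

The pairs along a path form a Markov chain. Indeed, given the pair at $e$, the earlier pairs depend only on the labels on one side of $e$, the later pairs only on those on the other side, and the two sides remain independent. Moreover, distant pairs are independent. It follows that $J_1B_1$ is nilpotent on the space $L_0^2(\nu)$ of functions of mean zero, and that
\begin{equation}\label{cov}
\langle u^\alpha,B_1(J_1B_1)^ru^{\alpha'}\rangle=c_{\alpha,r}\one\{\alpha=\alpha'\}.
\end{equation}

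The new ports are the pairs $(y,\omega)$, with law $\pi\otimes\nu$ and colour $\sigma(y)$. A vertex draws its $y$'s from $\psi$, and independently its $\omega$'s from the labelled tree. So the new vertex operator is $B'=B\otimes B_1$. With probability $1-\delta$, an edge uses the coupling $J\otimes J_1$. With probability $\delta$, it uses the density
\[
\kappa_*(y,y')+\varepsilon\sum_\alpha\Big(D_\alpha(y,y')u^\alpha(\omega')+D_\alpha(y',y)u^\alpha(\omega)\Big).
\]
This density is symmetric and has the right marginals. It is positive when the colours differ and zero otherwise. We thus have a soft model; call its edge operator $K'$.

The functions of mean zero split as $\cH\oplus\cC$, where $\cC=L^2(\pi)\otimes L_0^2(\nu)$. The operator $B'$ preserves both summands, and
\[
K'=\begin{pmatrix}(1-\delta)J+\delta K_*&\Lambda\\ \Lambda^*&(1-\delta)J\otimes J_1\end{pmatrix},\qquad
\Lambda(f\otimes g)=\delta\varepsilon\sum_\alpha\langle u^\alpha,g\rangle D_\alpha f .
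\]
The lower right block of $K'B'$ is nilpotent. Taking a Schur complement and using (\ref{cov}), we find that $\det(1-zK'B')$ on $\cH\oplus\cC$ equals $\det(\Phi(z)B)$ on $\cH$, where
\begin{equation}\label{Phi}
\Phi(z)=B^{-1}-z\big((1-\delta)J+\delta K_*\big)-(\delta\varepsilon z)^2\sum_{r\geq0}\big((1-\delta)z\big)^r\sum_\alpha c_{\alpha,r}Z_{\alpha,r}.
\end{equation}
It remains to choose the fields so that $\Phi(z)$ is invertible for $|z|\leq1/\mu$.

\emph{Approximation.} The matrix function $W=\frac12\Phi_0^{-1}\,d\Phi_0/dz$ is analytic on $U$. Let $V$ solve $dV/dz=VW$ with $V(0)=1$. Then $\Phi_0=V^T\Phi_0(0)V$, because both sides solve $dX/dz=W^TX+XW$ and agree at $0$.

By Runge's theorem, $W$ is a locally uniform limit on $U$ of matrix polynomials $W_j$. We may take them real, by symmetry of $U$. We may also make them agree with $W$ to order $r_0+2$ at $0$, by approximating the Taylor remainder of $W$ divided by the appropriate power of $z$. The corresponding solutions $V_j$ are entire and everywhere invertible. So the functions $V_j^T\Phi_0(0)V_j$ are entire, symmetric and everywhere invertible, and they converge to $\Phi_0$ locally uniformly on $U$.

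Fix a compact neighbourhood $U'\subset(1-\delta)U$ of $\Gamma$, and let $\gamma>0$. Take $j$ large, and then a long Taylor polynomial of $V_j^T\Phi_0(0)V_j$. This yields a polynomial $Q(z)=\sum_{r\geq r_0}Q_rz^r$ with real symmetric coefficients, such that $\|Q\|\leq\gamma$ on $U'$ and
\begin{equation}\label{target}
\Phi_0(z)-(\delta\varepsilon z)^2Q\big((1-\delta)z\big)\quad\mbox{is invertible for }|z|\leq1/\mu .
\end{equation}

\emph{The fields.} Put $c_{\alpha,0}=1$, and $c_{\alpha,r}=0$ for $0<r<r_0$. For $r\geq r_0$, define $c_{\alpha,r}$ by $\sum_\alpha c_{\alpha,r}Z_{\alpha,r}=Q_r$. Then (\ref{Phi}) is the matrix in (\ref{target}).

By Cauchy's estimate, $\|Q_r\|\leq\gamma R_0^{-r}$ for a fixed $R_0>\sqrt{\Delta-1}$. By (\ref{Zr}), $c_{\alpha,r}$ differs by $O(\gamma(\mu_0/R_0)^r)$ from the coordinate of $Q_r$ along $\varphi_\alpha\varphi_\alpha^T$. Since $R_0/\mu_0>\Delta-1$, the polynomial $\sum_{r\geq1}c_{\alpha,r}z^r$ is $O(\gamma)$ on a fixed neighbourhood of $\Gamma$. The implied constant does not depend on $\gamma$ or $Q$. For small $\gamma$, Lemma \ref{field} therefore provides independent fields $u^\alpha$ with these covariances.

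These fields use Gaussian labels, whereas we need a finite label set. Round the Gaussians symmetrically to finitely many values, and take the sign of $0$ to be $0$. The fields remain independent, of mean zero and of the same range. Only a fixed finite set of covariances can be nonzero, and they converge to the prescribed values as the rounding is refined. So for fine enough rounding, $\Phi$ remains invertible on the compact disc $|z|\leq1/\mu$.
\end{proof}

\section{Cutting the long paths.}

Once correlations decay much faster than the number of paths grows, we can cancel them one path at a time. The difficulty is that the corrections for overlapping paths might interfere. We avoid this by correcting only a family of paths no two of which overlap along any one path.

\begin{prop}\label{cut}
There is $L=L(k)$ such that every graph of maximum degree at most $\Delta$ and girth at least $32L$ carries a proper $L$-decoupled system. In this system, every proper colouring of an induced subgraph has positive weight.
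\end{prop}

\begin{proof}
Put $\mu=\Delta^{-3}$, and take a soft model $(Y,\pi,\sigma,\psi,\kappa)$ of rate less than $\mu$. Then
\[
M_\ell:=B(KB)^{\ell-1}=\Pi+O(\mu^\ell).
\]
All implied constants depend only on this model. Let $R\geq2$ be a large constant.

\emph{Edge states.} By softness, $\kappa=\delta\kappa_*+(1-\delta)\kappa_1$ for some $0<\delta<1$ and some coupling $\kappa_1$. Generate a triple $(y,h,y')$ as follows. With probability $1-\delta$, draw $(y,y')$ from $\kappa_1$ and set $h=(y,y')$. Otherwise let $h$ be a uniform nonempty proper subset of $[k]$, and draw $y$ and $y'$ independently from $\pi$, conditioned on $\sigma(y)\in h$ and $\sigma(y')\notin h$. Then $(y,y')$ has density $\kappa$, and $y$ and $y'$ are conditionally independent given $h$. Let $\nu$ now denote the law of $h$, restricted to its support.

On each edge of the graph, assign the roles of $y$ and $y'$ to the two ends arbitrarily. Let $a_{v,e}(y,h)$ be the joint density, with respect to $\pi\otimes\nu$, of the port at $v$ and the state $h$. For $e=vw$ we have
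\begin{equation}\label{glue}
\int a_{v,e}(y,h)\,a_{w,e}(y',h)\,d\nu(h)=\kappa(y,y').
\end{equation}
The support of $a_{v,e}$ is a connected bipartite graph, since any two colours lie in a common proper subset of $[k]$. Let $(\varphi_i)$ be a basis of the functions of $h$ of mean zero. Lemma \ref{flow} gives kernels $D^i_{v,e}$, vanishing wherever $a_{v,e}$ does, with
\[
\int D^i_{v,e}(y,h)\,d\pi(y)=\varphi_i(h),\qquad\int D^i_{v,e}(y,h)\,d\nu(h)=0 .
\]
We use the same kernels for all half-edges having the same role.

\emph{Cuts.} Partition the edges into $T=(2\Delta)^{R+1}$ classes, so that edges at distance at most $R$ in the line graph lie in different classes. Order the edges totally, first by class and then arbitrarily. An \emph{arch} is an $\ell$-path with $\ell\geq R$ whose inner edges are all lower than both its end edges. A \emph{cut} is an arch containing no other arch. We identify a path with its reversal.

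Put $L=4RT+1$. We claim that every $L$-path contains a cut. Among any $2RT+1$ consecutive edges there is a \emph{peak}, meaning an edge higher than the $R$ edges on each side of it. To find one, start in the middle and move to a higher edge within distance $R$ for as long as possible. Each move raises the class, so there are fewer than $T$ moves. An $L$-path thus contains two peaks. Walking from the lower peak towards the other until the first higher edge, we trace out an arch. This proves the claim, and shows that every cut has $\ell\leq L$.

\emph{The system.} Let $C=v_0\ldots v_{\ell+1}$ be a cut with end edges $e$ and $e'$. Call the half-edges $(v_1,e)$ and $(v_\ell,e')$ its \emph{tips}. We choose numbers $b^C_{ij}$ such that, for all $h$ and $h'$,
\begin{equation}\label{cancel}
\big\langle a_{v_1,e}(\cdot,h),M_\ell\,a_{v_\ell,e'}(\cdot,h')\big\rangle+\sum_{i,j}b^C_{ij}\big\langle D^i_{v_1,e}(\cdot,h),M_\ell\,D^j_{v_\ell,e'}(\cdot,h')\big\rangle=1 ,
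\end{equation}
the inner products being in $L^2(\pi)$. This is possible for the following reason. The first term differs from $1$ by a function of $(h,h')$ that is $O(\mu^\ell)$ and has both marginals zero. The function multiplying $b^C_{ij}$ also has both marginals zero, and equals $\varphi_i(h)\varphi_j(h')+O(\mu^\ell)$. For large $R$ these form a basis of the functions with zero marginals, so (\ref{cancel}) has a solution with $b^C_{ij}=O(\mu^\ell)$.

Introduce a uniform sign $\xi^C_{ij}$ for each $C$, $i$ and $j$. For each of these signs, add
\[
|b^C_{ij}|^{1/2}\,\xi^C_{ij}\,D^i_{v_1,e}\ \mbox{ to }\ a_{v_1,e},\qquad
\mathrm{sgn}(b^C_{ij})\,|b^C_{ij}|^{1/2}\,\xi^C_{ij}\,D^j_{v_\ell,e'}\ \mbox{ to }\ a_{v_\ell,e'} .
\]
Call the resulting kernels $\tilde a_{v,e}$. The total change at a half-edge is $O(\sum_{\ell\geq R}\Delta^\ell\mu^{\ell/2})$. So for large $R$, whatever the signs, $\tilde a_{v,e}(y,\cdot)$ is a probability density with the same support as $a_{v,e}(y,\cdot)$. This fixes $R$, and hence $L$.

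The variable $x_e$ consists of a state $h_e$ and of the signs of all cuts having $e$ as an inner edge. Under its reference law these are independent, and $h_e$ has law $\nu$. The law at $v$ is generated in three steps. First draw independent signs for all cuts having $v$ as an inner vertex. Next, independently, draw $\Delta$ ports from $\psi$, give one port $y_e$ to each edge at $v$, and let $x_v$ be their colour. Finally draw the $h_e$ independently, with densities $\tilde a_{v,e}(y_e,\cdot)$.

The signs occurring in $\tilde a_{v,e}$ are not part of $x_e$, and they average out. So $x_e$ has its reference law, and we have a system. It is proper, since supports are unchanged. Given a proper colouring of an induced subgraph, let each $h_e$ be a subset of $[k]$ compatible with the colours at the ends of $e$, and let all signs be $+1$. All the relevant $w_v$ are then positive, so the colouring has positive weight.

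\emph{Decoupling.} It suffices to show that the Markov chain along a cut $C$, with notation as above, makes $x_e$ and $x_{e'}$ independent. By the girth assumption, any other cut meets $C$ in a single subpath, if at all. So when we multiply $w_{v_1},\ldots,w_{v_\ell}$, the copies of each sign are identified to one uniform sign. The kernels of edges off $C$ integrate to $1$. There remain the $2\ell$ kernels $\tilde a_{v_i,f}$ with $1\leq i\leq\ell$ and $f$ an edge of $C$ at $v_i$. Call their half-edges \emph{active}.

First consider a cut $C'$ having $e$ as an inner edge. If $e'$ were also an inner edge of $C'$, then $C'$ would strictly contain $C$, which is impossible. If $C'$ had an active tip, the corresponding end edge would be an edge of $C$ higher than $e$. That edge can only be $e'$, so again $C'$ would strictly contain $C$. Thus the signs in $x_e$ occur neither in $x_{e'}$ nor in any active kernel. The same holds with $e$ and $e'$ exchanged.

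Now expand the product of the active kernels, and average over the remaining signs. Each sign occurs only at the two tips of its cut, and linearly at each. It can therefore contribute only if both tips are active. Its cut is then contained in $C$, and so equals $C$. By (\ref{glue}), the joint density of $x_e$ and $x_{e'}$ is the left-hand side of (\ref{cancel}), which is $1$.
\end{proof}

\section{The random graphs.}

\begin{lem}\label{sparse}
Let $G$ be $G(n,m)$ or $G_{n,d}$. There is a constant $C$, depending only on $c$ or $d$, such that for each fixed $L$ the following holds a.s.\ with $N=\lfloor e^{-CL}n\rfloor$. Every set of $a\leq N$ vertices spans at most $(1+\frac1{64L})a$ edges, and $G-F_0$ is $(N,L)$-sparse for some set $F_0$ of at most $\log n$ edges.
\end{lem}

\begin{proof}
For $G_{n,d}$ we may work in the configuration model. In both cases, any $b\leq n/4$ given pairs are all edges with probability at most $(C_1/n)^b$, for a constant $C_1$. Take $b=\lceil(1+\frac1{64L})a\rceil$. For $C$ large, the expected number of sets of $a\leq N$ vertices containing $b$ adjacent pairs is at most
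\begin{equation}\label{first}
\left(\frac{en}a\right)^a\left(\frac{eC_1a}n\right)^b\leq\left(C_2\left(\frac an\right)^{1/(64L)}\right)^a ,
\end{equation}
where $C_2$ depends only on $C_1$. If $C_2e^{-C/64}\leq1/2$, this is at most $2^{-a}$. It also tends to $0$ for each fixed $a$, so its sum over $a$ tends to $0$.

The expected number of cycles shorter than $64L$ is bounded. Let $F_0$ contain one edge of each. Consider a connected subgraph of $G-F_0$ with $a\leq N$ vertices. Either it is a tree, or $a\geq64L$ and its cycle rank is at most $1+a/(64L)\leq a/(32L)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(a) Let $d\leq\Delta$, and take $L$ from Proposition \ref{cut}. Then $G-F_0$ a.s.\ carries a proper $L$-decoupled system. By Lemmas \ref{sparse} and \ref{small}, every $G[A]$ with $|A|\leq N$ has a proper colouring, and this colouring has positive weight. Corollary \ref{restore} gives a pseudo-colouring of level $\Omega(n)$. The same argument applies to any subgraph of $G(n,m)$ of maximum degree at most $\Delta$.

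For the easy half, let $\mathsf A$ be the adjacency matrix and $-\lambda$ its least eigenvalue. Let $f_i$ be the vector $(X_{v,i}-1/k)_v$. Then $\sum_if_i^T(\mathsf A+\lambda)f_i$ is a sum of squares. Modulo the equations, in degree $2$, it equals $n((k-1)\lambda-d)/k$. By Friedman's theorem \cite{Fri}, a.s.\ $\lambda\leq2\sqrt{d-1}+o(1)$. So this constant is a.s.\ negative if $d^2>4(k-1)^2(d-1)$, which holds for $d\geq4(k-1)^2-1$.

(b) In each of $t$ rounds, delete all vertices of current degree at most $q=(k-1)^2$. Let $F_1$ be the set of edges that survive. Survival depends only on a neighbourhood of bounded radius, and $G(n,m)$ converges locally, in probability, to the Galton--Watson tree with offspring law $\Po(2c)$. Hence a.s.\ $|F_1|\leq(cb_t^2+o(1))n$, where
\[
b_0=1,\qquad b_{t+1}=\Pr\left(\Po(2cb_t)\geq q\right).
\]
Here $b_t$ is the probability that a vertex of the tree survives $t$ rounds when its parent is never deleted. This is the recursion for the $(q+1)$-core \cite{PSW}.

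The sequence $b_t$ decreases to a fixed point $b$. If $b>0$, then $\lambda=2cb$ in (\ref{gamma}) gives $\gamma_k\leq c$. So $b_t\to0$ when $c<\gamma_k$. Since $b_{t+1}\leq(2cb_t)^q$ and $q\geq4$, we then have $b_t\leq\exp(-2^t)$ for large $t$.

Orient the edges outside $F_1$ from surviving vertices to deleted ones, and from later rounds to earlier ones. The vertices of one round induce a graph of maximum degree at most $q$. Orient its edges in increasing order of a proper $(q+1)$-colouring. In-degrees are then at most $q$, and directed paths have at most $t(q+1)$ edges.

Put $L=2t(q+1)$ and $F=F_0\cup F_1$. By Lemma \ref{greedy}, $G-F$ carries a proper $L$-decoupled system. The level $s$ in Proposition \ref{psd} is at least $e^{-O(t)}n$, whereas $b_t$ is doubly exponentially small in $t$. So for a large fixed $t$, a.s.\ $|F|\leq s/4$. Apply Lemma \ref{small} to $G[A]$, leaving the edges of $F$ unoriented. This provides the colourings of positive weight, and Corollary \ref{restore} applies.

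(c) A pseudo-colouring of a graph is also one of each spanning subgraph. For the hard half we may therefore take $\varepsilon<1$ and $c=(2-\varepsilon)k^2$. Let $V_0$ be the set of vertices of degree greater than $(k-4)(4k-17)$, which is the value of $\Delta$ for $k-3$ colours. Since the mean degree is $(4-2\varepsilon)k^2$, the Poisson tail bound gives $|V_0|\leq e^{-\Omega(\varepsilon^2k^2)}n$ a.s., for large $k$.

Now use the left-hand side of (\ref{first}) with $b=\lceil3a/2\rceil$ and $C_1=O(k^2)$. It shows that a.s.\ every set of $a\leq n/(C_3k^6)$ vertices spans fewer than $3a/2$ edges, where $C_3$ is an absolute constant. For large $k$, every subgraph of $G[V_0]$ thus has a vertex of degree at most $2$. So $G[V_0]$ has a proper colouring with the last three colours. Fix one, and combine it with the pseudo-colouring of $G-V_0$ by the first $k-3$ colours given by the proof of (a).

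For the easy half, a graph has a refutation of degree $2$ as soon as its vector chromatic number exceeds $k$ (see \cite{BKM}). Banks and Trevisan \cite{BT} show that the vector chromatic number of the binomial random graph of mean degree $d$ is a.s.\ at least $(\frac12-o_d(1))\sqrt d$. By monotonicity the same holds for $G(n,m)$ with $d=2c$. For large $k$, this exceeds $k$ when $c\geq(2+\varepsilon)k^2$.
\end{proof}

It remains to evaluate $\gamma_3$. The derivative of $\lambda/\Pr(\Po(\lambda)\geq4)$ has the sign of
\[
\frac{\Pr(\Po(\lambda)\geq4)}{\Pr(\Po(\lambda)=4)}-4=\sum_{j\geq0}\frac{4!\,\lambda^j}{(j+4)!}-4 .
\]
This expression increases with $\lambda$ and vanishes at $\lambda=4.88\ldots$, where $\lambda/\Pr(\Po(\lambda)\geq4)=6.799\ldots$. Hence $\gamma_3=3.399\ldots$. Together with \cite{ACG}, this shows that for $2.3485<c<3.399$ the graph $G(n,m)$ a.s.\ has no 3-colouring, and that every sum-of-squares proof of this fact has linear degree and exponential size.

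\end{document}
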